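\documentclass[11pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\adh}{\mathrm{adh}}
\newcommand{\ex}{\mathrm{ex}}

\begin{document}

\title{Bidimensionality without Separability:\\ A PTAS for Longest Path in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Bidimensionality yields both subexponential parameterized algorithms and approximation schemes on $H$-minor-free graphs. {\sc Longest Path} is a standard example for the first kind of result. It lacks the separation property on which the approximation schemes of Demaine and Hajiaghayi [{\em SODA 2005}\,] and Fomin et al.\ [{\em SODA 2011}\,] depend. We prove that for every fixed graph $H$, {\sc Longest Path} and {\sc Longest Cycle} admit a deterministic $(1-\epsilon)$-approximation in time $n^{O(1/\epsilon)}$ on $H$-minor-free graphs, even with nonnegative weights on vertices and edges. With known hardness results this gives a dichotomy, assuming $\mathrm{P}\neq\mathrm{NP}$. On a class closed under topological minors, {\sc Longest Path} has a PTAS if the class excludes a minor, and has no constant factor approximation otherwise.

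The proof rests on an exchange lemma for cycles through prescribed edges, which uses no embedding. From it we derive a decomposition lemma that deletes edges rather than vertices and reduces the treewidth to $O(\epsilon^{-1}\log n)$. Every cycle can be rerouted around the deleted edges at a small expected loss, and these losses telescope along the clique-sums of the graph minor structure theorem.
\end{abstract}

\section{Introduction}

Many NP-hard problems become easier on graphs that exclude a fixed minor $H$. They can be solved in time subexponential in the size of the solution, and they can be approximated arbitrarily well in polynomial time. Bidimensionality theory~\cite{DFHT05,DH05,FLRS11} gives a common explanation. If the optimum does not increase under taking minors and is $\Omega(r^2)$ on the $r\times r$ grid, then the treewidth is $O(\sqrt{OPT})$, and both kinds of algorithms exploit this bound. {\sc Longest Path} is one of the basic problems of this type, and a path on $\ell$ vertices can be found in time $2^{O(\sqrt\ell)}n^{O(1)}$~\cite{DFT12}. The approximation half of the theory does not apply to it.

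A polynomial time approximation scheme (PTAS) for a maximization problem finds, for each fixed $\epsilon>0$, a solution of value at least $(1-\epsilon)OPT$ in polynomial time. The classical tools are the separator method of Lipton and Tarjan~\cite{LT80} and the shifting method of Baker~\cite{Baker94}. Demaine and Hajiaghayi~\cite{DH05} strengthened both for bidimensional problems with the {\em separation property}. Fomin, Lokshtanov, Raman and Saurabh~\cite{FLRS11} reduced the matter to one statement: for such problems, deleting $\epsilon\cdot OPT$ vertices suffices to make the treewidth bounded. For {\sc Longest Path} this statement is false, as a disjoint union of many large grids shows. There is also a deeper obstacle. Deleting a few vertices may break an optimal path into short pieces, and a path, unlike a travelling salesman's tour, cannot be repaired by reusing vertices.

On general graphs {\sc Longest Path} has no constant factor approximation unless $\mathrm{P}=\mathrm{NP}$~\cite{KMR97}, even on cubic Hamiltonian graphs~\cite{BST99}. Improving on~\cite{BH03,Gabow07}, Gabow and Nie~\cite{GN08} find a path of length $\exp(\Omega(\sqrt{\log OPT}))$. Better guarantees are known in special cases, such as graphs of bounded degree~\cite{FMS02} and solid grid graphs~\cite{AB15}. We know of no published constant factor approximation on $H$-minor-free graphs for any non-planar $H$.

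The earlier work closest to our method concerns cycles through $k$ given terminals. Gahlawat, Rathod and Zehavi~\cite{GRZ25} proved that in a planar graph, a vertex separated from the terminals by $c\log k$ concentric cycles is irrelevant, for a suitable constant $c$. Following Adler et al.~\cite{AKKLST17}, they consider a solution with as few edges as possible outside the concentric cycles, and they reroute parallel segments of it. We borrow this extremal choice and the idea of logarithmic depth. Reducing crossings by local exchanges is also reminiscent of Arora's patching lemma~\cite{Arora98}. These tools leave several difficulties. In our problem all vertices carry weight, so room for rerouting must be paid for. A minor-free graph has handles, vortices and apices, and its cycles do not come with an inside. Finally, it is built by clique-sums of unbounded depth, so we cannot afford a fixed loss at each level.

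In this paper we give a PTAS for weighted {\sc Longest Path} and {\sc Longest Cycle} on every class excluding a fixed minor. The proof has three ingredients. The first is an exchange lemma (Lemma~\ref{lem:exchange}) in which concentric cycles are replaced by arbitrary disjoint connected sets. It uses only the sparsity of minors. It implies that the number of strands of a suitably chosen cycle decays exponentially inside a layered region whose weight we have agreed to give up. The second is a way of choosing such regions. We use Baker's random shift with period $h$, but give up a set of $m$ vertices in a graph of $W$ vertices with probability only $O(\log(2W/m)/h)$. Along nested clique-sums these probabilities add up to $O(\log n/h)$. The third is that once two strands remain, all but five edges between two consecutive layers can be deleted, and the five edges can be chosen without knowing the cycle. We are left with treewidth $O(h)$, and take $h=O(\epsilon^{-1}\log n)$.

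The scheme also handles paths with prescribed ends, unions of a bounded number of disjoint paths, and cycles through as many terminals as possible. Among classes closed under topological minors it covers every class on which a PTAS is possible, assuming $\mathrm{P}\ne\mathrm{NP}$. Unlike the schemes of~\cite{FLRS11}, it is not an EPTAS: the degree of the polynomial depends on $\epsilon$.

\section{Definitions and Notations}

Graphs are finite and simple, $n=|V(G)|$, and logarithms are binary. We write $N(X)$ for the set of vertices outside $X$ with a neighbour in $X$. A vertex set is {\em connected} if it induces a connected subgraph. A {\em linear forest} is a disjoint union of paths. Weights are nonnegative rationals, and running times omit a factor polynomial in their encoding length.

\paragraph{Minors.} The graph $H$ is fixed, and constants in $O(\cdot)$ may depend on it. By Mader's theorem~\cite{Mader67} there is $d=d(H)\ge1$ such that every $H$-minor-free graph on $m$ vertices has at most $dm$ edges.

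\paragraph{Treewidth.} In a rooted tree decomposition with bags $\beta(t)$, let $\gamma(t)$ be the union of the bags in the subtree of $t$. The {\em adhesion set} $\adh(t)$ is the intersection of $\beta(t)$ with the bag of the parent. The {\em torso} of $t$ is $G[\beta(t)]$ with the adhesion sets of $t$ and of its children turned into cliques. To {\em absorb} a vertex $v$ is to replace it by $N(v)$ in every bag containing it. This gives a tree decomposition of $G-v$ with $N(v)$ in one bag. Absorbing pairwise nonadjacent vertices of degree at most $k$, where $k\ge1$, multiplies the bag sizes by at most $k$.

If $G$ has treewidth $w$, a decomposition of width $O(w)$ can be found in time $2^{O(w)}n^{O(1)}$~\cite{RS13}. A graph of Euler genus $g$ and radius $r$ has treewidth $O((g+1)r)$~\cite{Eppstein00,DMW17}. Euler genus is additive over blocks~\cite{MT01}. For a connected graph of bounded Euler genus, a cellular embedding of minimum Euler genus can be found in polynomial time~\cite{Mohar99}.

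\paragraph{The structure theorem.} We use the theorem of Robertson and Seymour~\cite{RS16} in the following form. See~\cite[Theorem~4]{DKMW12} for the statement and~\cite{DHK05} for the algorithm.

\begin{proposition}\label{prop:structure}
There is $k=k(H)$ such that, given an $H$-minor-free graph, one can compute in polynomial time a rooted tree decomposition with adhesion sets of size at most $k$ and the following data for each node $t$.
\begin{enumerate}\setlength\itemsep{0mm}
\item A set $A_t$ of at most $k$ {\em apices} with $\adh(t)\subseteq A_t\subseteq\beta(t)$.
\item A representation of the torso minus $A_t$ as the union of a graph $G_0$, embedded in a surface of Euler genus at most $k$, and at most $k$ pairwise disjoint {\em vortices} $G_i$. Each set $\Omega_i=V(G_0)\cap V(G_i)$ lies on the boundary of a disc, and the interiors of these discs avoid $G_0$ and each other. Each $G_i$ has a path decomposition $(B_u)_{u\in\Omega_i}$, ordered along the disc, with $u\in B_u$ and $|B_u|\le k$.
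\end{enumerate}
Moreover, for every child $s$ of $t$, the set $\adh(s)\setminus A_t$ has at most three vertices or consists of vertices of vortices only.
\end{proposition}

\paragraph{Representative matchings.} The following is a special case of the rank-based approach of Bodlaender, Cygan, Kratsch and Nederlof~\cite{BCKN15}.

\begin{proposition}\label{prop:rank}
Given a family $\mathcal F$ of weighted perfect matchings on a set $Z$, one can compute in time $|\mathcal F|^{O(1)}2^{O(|Z|)}$ a subfamily $\mathcal F'$ of size at most $2^{|Z|}$ with the following property. If a member of $\mathcal F$ forms a single cycle with some perfect matching on $Z$, then so does a member of $\mathcal F'$ of at least the same weight.
\end{proposition}

\paragraph{Arcs and cheap cycles.} Let $T$ be a nonempty set of edges. A {\em $T$-cycle} is a cycle containing $T$. The {\em arcs} of a $T$-cycle $P$ are the paths that remain when the edges of $T$ are deleted from $P$. For a vertex set $Q$, let $a(Q)$ be the number of arcs that meet $Q$.

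Let $\cQ$ be a family of disjoint connected sets, none containing an end of an edge of $T$. An edge is {\em free} if both its ends lie in the same member of $\cQ$. A $T$-cycle is {\em cheap} if it has as few non-free edges as possible. The {\em excess} of a subfamily $\cQ'$ is
$$\ex(\cQ')=\sum_{Q\in\cQ'}\max\{a(Q)-2,\,0\}.$$

\paragraph{Layerings.} The next definition isolates what we need from an almost embedded torso. Its atoms will be the vertices of the torso and the subgraphs glued to it.

\begin{definition}\label{def:layering}
A {\em $\kappa$-layering} of a graph $K$ consists of a partition of $V(K)$ into connected sets called {\em atoms}, a rooted tree, an assignment of atoms to nodes in which every node receives an atom, and at most $\kappa$ {\em marked} nodes, including the root. The {\em level} $\ell(x)$ of a node is its depth. The {\em part} $Q_x$ is the union of the atoms assigned to $x$, and $V_x$ is the union of the parts in the subtree of $x$. We require the following.
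\begin{enumerate}\setlength\itemsep{0mm}
\item[(L1)] Every part other than the root part is connected. Every component of $K$ meets the root part.
\item[(L2)] Every atom outside the root part is a single vertex or has at most three neighbours.
\item[(L3)] If an edge joins distinct parts $Q_x$ and $Q_y$ with $\ell(x)\le\ell(y)$, then $\ell(y)=\ell(x)+1$. Moreover, either $x$ is the parent of $y$, or both $x$ and the parent of $y$ are marked.
\item[(L4)] After each atom is contracted to a vertex, any $j$ consecutive levels induce a graph of treewidth at most $\kappa j$.
\end{enumerate}
\end{definition}

Marking $j$ further nodes turns a $\kappa$-layering into a $(\kappa+j)$-layering.

\section{Rerouting Cycles in Minor-Free Graphs}

Our first lemma says that a cheap cycle cannot bring three arcs close together too often. Put $C=4d(1+4d)$.

\begin{lemma}\label{lem:exchange}
Let $P$ be a $T$-cycle in an $H$-minor-free graph, cheap with respect to $\cQ$. Then every $\cQ'\subseteq\cQ$ satisfies $\ex(\cQ')\le C\cdot a(\bigcup\cQ')$.
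\end{lemma}

\begin{proof}
We may assume that every member of $\cQ'$ meets $P$. Call a maximal subpath of $P$ inside some $Q\in\cQ'$ a {\em bead}. Partition $Q$ into connected sets, each containing exactly one bead, and contract each of these sets to a vertex, which we also call a bead. An edge between two beads of $Q$ is a {\em link} with {\em label} $Q$. The links labelled $Q$ connect all beads of $Q$, and links with different labels have no common end. We keep the names of $P$ and its arcs after the contraction.

No $T$-cycle made of edges of $P$ and links can use a link. Indeed, such a cycle omits an edge of $P$ at an end of the link, and that edge is not free. Routing the cycle through the contracted sets adds only free edges, so we would obtain a cheaper $T$-cycle. In particular, no link has both ends on the same arc.

Let $m=a(\bigcup\cQ')$. Call two arcs {\em neighbours} if a link joins them. Contracting the $m$ arcs that contain beads shows that there are at most $dm$ pairs of neighbours. Orient $P$, which orders the vertices of each arc. A {\em double link} between two arcs is a pair of links between them with four distinct ends.

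Let $B$ and $B'$ be distinct neighbours of $A$, such that $P$ traverses them in the order $A,B,B'$. We claim:
\begin{quote}
$(\ast)$ If a double link to $B$ has ends $x_1<x_2$ on $A$, and a double link to $B'$ has ends $y_1<y_2$ on $A$, then $y_1<x_2$.
\end{quote}
Suppose that $x_2\le y_1$, and let the links to $B$ be $x_1b_1$ and $x_2b_2$. Remove the edges and inner vertices of the subpaths of $P$ between $x_1,x_2$ on $A$ and between $b_1,b_2$ on $B$, and add these two links. If $b_1<b_2$, the result is a $T$-cycle, a contradiction. If $b_2<b_1$, the result consists of two disjoint cycles. One follows $P$ from $x_2$ to $b_2$, and so contains the subpath from $y_1$ to $y_2$. The other follows $P$ from $b_1$ to $x_1$, and so contains $B'$. The same operation with the double link to $B'$ merges them into one $T$-cycle, again a contradiction. This proves $(\ast)$.

For neighbours $A,B$ we now define a subpath $I_{A,B}$ of $A$. If there is no double link between them, it is empty. Otherwise, among these double links let $r_B$ be the earliest possible second end on $A$, and let $l_B$ be the latest possible first end on $A$. Put $I_{A,B}=\{x\in A: r_B\le x\le l_B\}$. By $(\ast)$ we have $l_{B'}<r_B$ whenever both are defined and the order is $A,B,B'$. Hence for fixed $A$ the subpaths $I_{A,B}$ are disjoint.

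Two $A$--$B$ links with different labels form a double link. So all $A$--$B$ links that end before $r_B$ have one label, and so do all that end after $l_B$. Thus the $A$--$B$ links with an end in $A\setminus I_{A,B}$ carry at most two labels. This also holds when there is no double link.

Cut each of the $m$ arcs $A$ into {\em segments}: the nonempty subpaths $I_{A,B}$ and the maximal subpaths that remain. There are at most $m+4dm$ segments, so at most $d(1+4d)m$ pairs of segments are joined by a link. Call the pairs $\{I_{A,B},I_{B,A}\}$ {\em special}. The special pairs form a matching, and the links between any other pair carry at most two labels.

Fix $Q\in\cQ'$, and let $p\ge a(Q)$ be the number of segments containing its beads. The links labelled $Q$ connect these segments. So they join at least $p-1$ pairs, of which at most $p/2$ are special. Hence $Q$ labels a link for at least $(a(Q)-2)/2$ non-special pairs. Summing over $Q$ gives $\ex(\cQ')/2\le 2d(1+4d)m$.
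\end{proof}

When only two arcs are involved, rerouting is a question of $2$-connectivity.

\begin{lemma}\label{lem:two}
Let $P$ be a $T$-cycle in $G$, and let $\cA$ be a set of one or two arcs, each with at least one edge. Let $Y$ be a subgraph of $G$ that has no edge of $T$ and meets $P$ only in vertices of these arcs. Suppose that for each $A\in\cA$, the ends of $A$ are connected in $Y$ and stay connected after deleting any one vertex outside $A$. Then there is a $T$-cycle consisting of edges of $Y$ and edges of $P$ outside the arcs of $\cA$.
\end{lemma}

\begin{proof}
One arc is simply replaced by a path in $Y$. Suppose that $P$ traverses two arcs, from $a$ to $a'$ and from $b$ to $b'$. The rest of $P$ consists of an $a'$--$b$ path and a $b'$--$a$ path. Every vertex misses one of the arcs, so no single vertex separates $\{a,b'\}$ from $\{a',b\}$ in $Y$. By Menger's theorem $Y$ has two disjoint paths between these sets. They join $a$ to $a'$ and $b'$ to $b$, or $a$ to $b$ and $b'$ to $a'$. In both cases they form a single cycle with the rest of $P$.
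\end{proof}

\begin{lemma}\label{lem:five}
Let the vertex set of a graph $J$ be partitioned into sets $J_1,J_2,J_3,J_4$, each connected or empty, with edges only inside a set or between consecutive sets. Let $\Delta$ be the set of edges between $J_2$ and $J_3$. In polynomial time one can find $F\subseteq\Delta$ with $|F|\le5$, nonempty if $\Delta$ is, with the following property. For every set $N$ of at most one vertex, any two vertices of $J_1\cup J_4$ that are connected in $J-N$ are connected in $J-N-(\Delta\setminus F)$.
\end{lemma}

\begin{proof}
Assume $\Delta\ne\emptyset$ and put one of its edges in $F$. Next consider the $J_1$--$J_3$ paths with all inner vertices in $J_2$, if there are any. Give capacity two to the vertices of $J_2$ that lie on all these paths, and capacity one to the other vertices of $J_2$. Every cut has capacity at least two. An integral flow of value two gives two such paths, and for each $v\in J_2$ one of them avoids $v$ if any such path does. Each has exactly one edge in $\Delta$, which we add to $F$. Do the same for $J_2$--$J_4$ paths through $J_3$.

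Take a path in $J-N$ with ends in $J_1\cup J_4$. If $N$ avoids $J_2\cup J_3$, replace each of its edges in $\Delta$ by a walk through $J_2$, the first edge of $F$, and $J_3$. If $N=\{v\}\subseteq J_2$, consider each maximal subpath in $J_2$ together with the two vertices next to it. If both are in $J_1$, keep it. If both are in $J_3$, replace it by a path in $J_3$. Otherwise replace it by a walk through $J_1$, a chosen path that avoids $v$, and $J_3$. The case $v\in J_3$ is symmetric.
\end{proof}

\section{Sparsifying Layered Graphs}

We can now prove the decomposition lemma. The set $X$ in it is the set of vertices whose weight we give up. These vertices are not deleted, since they provide the room for rerouting.

\begin{lemma}\label{lem:main}
There is an integer $M=M(H)$ with the following property. Let $K$ be an $H$-minor-free graph on $W\geq1$ vertices with a given $\kappa$-layering, and let $h\ge18\kappa M\log(2W)$ be an integer. In time polynomial in $W$ and $h$ one can compute a nonempty list of at most $h$ pairs $(X,K')$, where $X$ is a union of atoms and $K'$ is obtained from $K$ by deleting edges between different parts, such that:
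\begin{enumerate}\setlength\itemsep{0mm}
\item[(i)] No $X$ meets a marked part. Each atom $\alpha$ lies in $X$ for at most a fraction $18M\log(2W/|\alpha|)/h$ of the pairs.
\item[(ii)] Contracting the atoms of $K'$ gives a graph of treewidth $O(\kappa^2h)$.
\item[(iii)] Let $G^*$ be an $H$-minor-free graph containing $K$ as an induced subgraph, in which every edge leaving $V(K)$ has an end in a marked part. Let $T$ be a nonempty set of edges with no end in $X$. If $G^*$ has a $T$-cycle, then it has one that avoids $E(K)\setminus E(K')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=C/(C+1)$ and $c=4+18/(1-\sqrt q)$. Choose an integer $M\ge 2c+22$ with $2^{1/M}\le q^{-1/2}$. Let $D=\lfloor M\log(2W)\rfloor$, so that $M\le D\le h$.

\paragraph{Choosing $X$.} Let $x$ be a node and $1\le m\le|V_x|$. An integer $\sigma\ge0$ is {\em bad for $(x,m)$} if
\begin{enumerate}\setlength\itemsep{0mm}
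\item[(B1)] $|\sigma-\ell(x)|\le M\log(2W/m)$, or
\item[(B2)] for some $s\ge1$, the path from the root to $x$ has nodes $y,y'$ at levels $\sigma-s$ and $\sigma+s$ with $|V_y|>2^{s/M}|V_{y'}|$.
\end{enumerate}
At most $3M\log(2W/m)$ integers satisfy (B1). For (B2) we use the covering argument familiar from the Hardy--Littlewood maximal inequality. Along the path from the root to $x$, the quantity $\log|V_y|$ is nonincreasing and drops by at most $\log(W/m)$ in total. Each $\sigma$ satisfying (B2) is the centre of an interval $[\sigma-s,\sigma+s]$ on which it drops by more than $s/M$. A minimal subfamily of these intervals with the same union covers each point at most twice, so its radii sum to at most $2M\log(W/m)$. The union thus contains at most $6M\log(W/m)$ integers. Altogether at most $9M\log(2W/m)$ integers are bad for $(x,m)$.

Call a residue modulo $h$ {\em admissible} if none of its nonnegative representatives is bad for $(x,1)$ with $x$ marked. At least $h/2$ residues are admissible, and we produce one pair for each. Fix one, and let $\Lambda$ be its set of nonnegative representatives. An atom $\alpha$ assigned to $x$ is put in $X$ if some $\sigma\in\Lambda$ is bad for $(x,|\alpha|)$. An integer bad for $(x,m)$ is bad for $(x,1)$, so (i) follows.

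\paragraph{Cut nodes.} Atoms outside $X$ {\em survive}. A node $x$ is {\em live} if $V_x$ contains a surviving atom, and {\em dead} otherwise. Marked nodes are live. By (B1), every $\sigma\in\Lambda$ differs by more than $D$ from the level of every marked node. In particular $\sigma>D$. Call $z$ a {\em cut node} if
\begin{itemize}\setlength\itemsep{0mm}
\item $z$ is live and $\ell(z)\in\Lambda$ (first kind), or
\item the ancestor $D$ levels above $z$ is dead and has its level in $\Lambda$ (second kind).
\end{itemize}

Fix a cut node $z$ at level $\tau$. For $0\le s\le D$ let $z^s$ be its ancestor at level $\tau-s$. Let $S$ consist of the live nodes together with $z$ and its ancestors. Let $S_s$ be the set of nodes of $S$ in the subtree of $z^s$ with level at most $\tau+s$. For $x\in S$, let $L_x$ be $V_x$ minus the sets $V_y$ of its children $y\in S$. Thus $L_x$ is $Q_x$ together with some dead subtrees. We record three facts.

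\medskip\noindent
(F1) {\em For $x\in S_D$, the set $L_x$ is connected and meets no marked part. For $x\in S_{D-1}$, every edge leaving $L_x$ ends in a set $L_y$, where $y$ is the parent of $x$ or a child of $x$ in $S$.}

No node of $S_D$ is marked: for the first kind because of its level, and for the second because it is dead. If $y\notin S$ is a child of $x\in S_D$, then $y$ is dead, and (L3) gives $N(V_y)\subseteq Q_x$. By (L1), $Q_x$ is connected and every component of $K[V_y]$ has a neighbour in it. So $L_x$ is connected. If $x\in S_{D-1}$, its parent is unmarked too, and the last assertion follows from (L3).

\medskip\noindent
(F2) {\em Let $1\le s\le D$. At most $2^{s/M}$ nodes of $S_s$ have level $\tau+s$. The sets $L_x$ with $x\in S_s$ contain at most $2^{s/M}/2$ surviving atoms in total, and none if $s\le M$. Each of these atoms has at most three neighbours.}

For the second kind there are no such nodes or atoms. For the first kind, $\tau\in\Lambda$ and $S$ is the set of live nodes. A node $y\in S_s$ at level $\tau+s$ has a surviving atom in $V_y$, for which (B2) fails. So $|V_y|\ge2^{-s/M}|V_{z^s}|$, and these sets are disjoint subsets of $V_{z^s}$. A surviving atom $\alpha$ in $L_x$ is assigned to $x$ itself. As (B1) fails for it, $|\alpha|>2W\cdot2^{-s/M}\ge1$. This gives the count, and (L2) gives the bound on neighbours.

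\medskip\noindent
(F3) {\em The set $S_{M-1}$ is a path through $z$ with at most one node on each level.}

This is clear for the second kind. For the first kind, (F2) shows that every node of $S_{M-1}$ has a live descendant at level $\tau+M-1$, and that there is only one such node.

\medskip
For $|i|\le M-1$, write $L_i$ for the set $L_x$ of the node $x\in S_{M-1}$ at level $\tau+i$. Put $L_i=\emptyset$ if there is no such node. These {\em layers} are subsets of $X$, each connected or empty, and $N(L_i)\subseteq L_{i-1}\cup L_{i+1}$ for $|i|<M-1$. The set $\Delta_z$ of edges between $L_{-1}$ and $L_0$ is exactly the set of edges between $Q_z$ and the part of its parent.

\paragraph{Constructing $K'$.} Process the cut nodes in any order. For the current $z$, apply Lemma~\ref{lem:five} to the current graph on $Z=L_{-2}\cup L_{-1}\cup L_0\cup L_1$. Let $F_z\subseteq\Delta_z$ be the result, and delete $\Delta_z\setminus F_z$. The two parts involved are connected, and they stay adjacent if they were. So (L1) is preserved, and (L2)--(L4) are preserved trivially. Hence (F1)--(F3) hold in the current graph at every step. The final graph is $K'$.

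\paragraph{Proof of (ii).} We work in $K'$ with its atoms contracted. Remove from the tree the edge above each cut node, and call the resulting subtrees {\em regions}. Every downward path on $h+D$ nodes contains a cut node, so a region spans at most $2h$ levels. The parent of a cut node is unmarked. So by (L3), an edge between regions either belongs to some $F_z$ or joins two regions containing marked nodes.

Merge the at most $\kappa$ regions containing marked nodes into one, and set aside the at most $5\kappa$ edges of the sets $F_z$ at their top nodes. Now the regions form a tree rooted at the merged region. Every other region, with top node $z$, is joined to its parent region only by $F_z$.

Take a region together with the parts $Q_z$ at the tops of its child regions. This graph occupies at most $4\kappa h$ levels, so by (L3) and (L4) its treewidth is at most $4\kappa^2h$. Contract each such $Q_z$ to a vertex, which has degree at most five, and absorb it. We get a decomposition of the region of width $O(\kappa^2h)$ in which the upper ends of each $F_z$ share a bag. Add these ends to all bags of the corresponding child region, and attach its decomposition at that bag. Finally, add the ends of the edges set aside to all bags. This proves (ii).

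\paragraph{Proof of (iii): few arcs come near $z$.} It suffices to treat a single deletion step. So let $K$ and $G^*$ denote the current graphs, and suppose that $G^*$ has a $T$-cycle. By (F1), the sets $L_x$ with $x\in S_D$ have no neighbours outside $V(K)$.

Let $\cQ$ consist of the components of $K[L_x\cap X]$ over all $x\in S_D$. Deleting an atom with at most three neighbours creates at most two new components. So a node with $j$ surviving atoms contributes at most $1+2j$ members. Let $P$ be a $T$-cycle in $G^*$ that is cheap with respect to $\cQ$. Let $\cQ_s$ consist of the members contributed by $S_s$, and put
$$E_s=\ex(\cQ_s),\qquad N_s=a\Big(\bigcup\cQ_s\Big).$$

Let $1\le s\le D$, and let $\partial_s$ consist of $z^s$ and the nodes of $S_s$ at level $\tau+s$. This set is disjoint from $S_{s-1}$. An arc counted by $N_{s-1}$ has its ends outside $X$, so it leaves $\bigcup\cQ_{s-1}$. By (F1), it then enters a surviving atom at a node of $S_s$ or a member contributed by $\partial_s$. At most six edges of $P$ enter each such atom, so by (F2) at most $3\cdot2^{s/M}$ arcs do the former. Also by (F2), $\partial_s$ contributes at most $1+2\cdot2^{s/M}\le3\cdot2^{s/M}$ members, and their excess is at most $E_s-E_{s-1}$. Therefore
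\begin{equation}\label{eq:boundary}
N_{s-1}\le E_s-E_{s-1}+9\cdot2^{s/M}.
\end{equation}
Lemma~\ref{lem:exchange} gives $E_{s-1}\le CN_{s-1}$, and hence $E_{s-1}\le q\,(E_s+9\cdot2^{s/M})$.

We have $E_D\le W$, $q\le2^{-2/M}$ and $D-M\ge M\log W-1$. Iterating the last inequality yields
$$E_M\le q^{D-M}W+18\sum_{j\ge1}\big(q\,2^{1/M}\big)^j\le4+\frac{18}{1-\sqrt q}=c.$$
By~(\ref{eq:boundary}), also $N_{M-1}\le c+18$. The members of $\cQ_{M-1}$ are exactly the nonempty layers. So at most $c+18$ arcs meet the layers, and at most $c$ layers are met by more than two arcs.

\paragraph{Proof of (iii): at most two arcs meet $Z$.} Choose $j$ with $2\le j\le M-1$ and $a(L_j)\le2$. We show that every arc meeting $Z$ meets $L_j$. Suppose that an arc $A$ contains $u\in Z$ and avoids $L_j$. The ends of $A$ lie outside all layers. So, followed from $u$ in either direction, $A$ passes through all of $L_{-3},\dots,L_{-(M-1)}$.

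At least $M-3-c>c+18$ of these layers are met by at most two arcs, one of which is $A$. By the pigeonhole principle, two of them, $L_i$ and $L_{i'}$ with $i<i'$, are met by the same set of at most two arcs. Call the second arc $B$ if it exists. Remove from $A$ the maximal subpath through $u$ that avoids $L_{i'}$. Two paths $A_1,A_2$ remain, each containing an end of $A$, and each meets both $L_i$ and $L_{i'}$. Put
$$Y=K[L_i]\cup K[L_{i'}]\cup A_1\cup A_2\cup B.$$
Any vertex outside $A$ misses one of the two layers, and that layer joins $A_1$ to $A_2$. So Lemma~\ref{lem:two} applies. The resulting $T$-cycle uses only free edges and edges of $P$. It omits the non-free edge from $A_1$ to the removed subpath. This contradicts the choice of $P$, so at most two arcs meet $Z$.

\paragraph{Proof of (iii): rerouting.} If no arc meets $Z$, then $P$ avoids $\Delta_z$. Otherwise let $Y$ be the union of $K[Z]$ and the arcs meeting $Z$, with the edges of $\Delta_z\setminus F_z$ removed. Let $A$ be one of these arcs. Every maximal subpath of $A$ in $Z$ has its ends in $L_{-2}\cup L_1$. By Lemma~\ref{lem:five} it can be replaced by a walk in $Y$, and this walk can avoid any one given vertex outside $A$. Lemma~\ref{lem:two} now gives a $T$-cycle avoiding $\Delta_z\setminus F_z$, which completes the proof.
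\end{proof}

\section{Approximation Schemes}

We first look for a heavy cycle through a given edge $e_0=ab$ of an edge-weighted $H$-minor-free graph $G$. Apply Proposition~\ref{prop:structure} to $G-\{a,b\}$, and add $a$ and $b$ to every bag and every apex set. We increase $k$ by two, and define the adhesion set of the root to be $\{a,b\}$.

A {\em piece at $t$} is the vertex set $\Pi$ of a component of $G[\gamma(t)\setminus\adh(t)]$. Thus $N(\Pi)\subseteq\adh(t)$, and no piece contains $a$ or $b$. The {\em children} of $\Pi$ are the components of $G[\Pi\setminus\beta(t)]$. Each is a piece at a child of $t$. Put $U=\Pi\setminus A_t$ and $K=G[U]$, and note that $N(U)\subseteq A_t$.

\paragraph{Layerings of pieces.}

\begin{lemma}\label{lem:layering}
There is $\kappa_0=\kappa_0(H)$ such that, if $U\ne\emptyset$, one can compute in polynomial time a $\kappa_0$-layering of $K$ whose atoms are the vertices of $U\cap\beta(t)$ and the children of $\Pi$.
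\end{lemma}

\begin{proof}
The {\em attachments} of a child are its neighbours in $U$. They form a clique in the torso. There are at most three of them unless all are vortex vertices. Note that an edge of the torso minus $A_t$ with a non-vortex end belongs to $G_0$.

{\em An embedded graph.} Define $R$ on the vertex set $(U\cap V(G_0))\cup\bigcup_i\Omega_i\cup\{r\}$, where $r$ is new. Keep an edge of $G_0$ if it is an edge of $K$ or joins two attachments of one child. Join consecutive vertices of each $\Omega_i$, and join $r$ to all vertices of each $\Omega_i$. Finally, for each component of $K$ that meets $\beta(t)$ but no vortex, join $r$ to one of its vertices in $\beta(t)$.

The edges of the last kind are bridges. The others can be drawn after adding at most $k$ handles, so $R$ has Euler genus $g\le3k$. To see that $R$ is connected, follow a path of $K$ from a given vertex until it first reaches a vortex or a neighbour of $r$. Shortcutting its passages through children gives a walk in $R$. Fix a cellular embedding of $R$ of Euler genus $g$. If $R$ has no edges, we assign all atoms to the root and are done.

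{\em The tree.} The {\em height} of a vertex or face is half its distance from $r$ in the vertex--face incidence graph. Vertices have integer heights, and the neighbours of $r$ have height $1$. Subdivide each edge between heights $m$ and $m+1$ by a vertex of height $m+\frac12$. Both faces at such an edge also have height $m+\frac12$. Then insert into each face a vertex of its height, joined to all corners of the face. In the resulting multigraph $R^+$ every face is a triangle, and adjacent vertices differ in height by at most $\frac12$.

A {\em cluster} is a component of the subgraph of $R^+$ induced by one height. Let $\Gamma$ be the simple graph obtained by contracting all clusters. The contraction maps the cycle space of $R^+$ over $GF(2)$ onto that of $\Gamma$. Each face boundary meets at most two clusters and is therefore mapped to zero. By Euler's formula, the cycle space of $R^+$ modulo the face boundaries has dimension $g$. So the cycle space of $\Gamma$ has dimension at most $g$.

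Every cluster other than $\{r\}$ has a neighbour whose height is smaller by $\frac12$. Choosing one for each gives a spanning tree of $\Gamma$, with at most $g$ edges left over. The root of our layering stands for all clusters of heights $0$ and $1$. The other nodes are the clusters of integer height $m\ge2$. Such a node has level $m-1$, and its parent is the node of its grandparent in the spanning tree.

Call a cluster of half-integer height {\em exceptional} if it is incident with a leftover edge. Mark the root, the nodes of all neighbours of smaller height of exceptional clusters, and the parent of each non-root node incident with a leftover edge. This marks at most $3g+1$ nodes.

We check that the edges of $R$ satisfy (L3). An edge between distinct nodes $x$ and $y$, with $x$ of smaller height, has its midpoint in a cluster $f$ adjacent to both. If both adjacencies are tree edges, then $x$ is the parent of $y$. Otherwise $f$ is exceptional, so $x$ is marked. The parent of $y$ is then marked as well: as a neighbour of $f$ if $fy$ is a tree edge, and by the last rule if it is not.

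{\em The atoms.} Assign each vertex of $U\cap V(G_0)$ to the node of its cluster, and the remaining vertices of $U\cap\beta(t)$ to the root. Then all vortex vertices of $U$ are at the root. A child whose attachments all lie at the root, or which has none, is assigned to the root. Any other child has at most three attachments, all in $G_0$, and any two of them are adjacent in $R$ unless both are vortex vertices. So they lie in at most two nodes. Assign the child to a node containing the most attachments.

An edge of $R$ inside a non-root node is an edge of $K$ or joins two attachments of a child. In the second case that child is assigned to the same node. Hence non-root parts are connected. Every component of $K$ meets the root part by construction, so (L1) holds, and so does (L2). Whenever an edge of $K$ joins two parts, an edge of $R$ joins the same two nodes, which gives (L3).

For (L4), consider $j$ consecutive levels. They correspond to an interval of at most $j+1$ integer heights. Add the vertex--face incidences to $R$, delete everything of larger height, and contract everything of smaller height, which is a connected set, to one vertex. The result has Euler genus at most $g$ and radius $O(j)$. So these heights induce a subgraph of $R$ of treewidth $O(j)$.

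If the root level is included, replace each $u\in\Omega_i$ by $B_u$ in all bags, as in~\cite{Grohe03}. Consecutive vertices of $\Omega_i$ are adjacent in $R$, so we obtain a tree decomposition that also covers the vortices, with bags at most $k$ times larger. The attachments of a child within these levels form a clique in the graph now covered, so they share a bag. We attach a new bag for the child there. This proves (L4).
\end{proof}

\paragraph{Approximation scheme for cycles through an edge.}
A {\em frame} for a piece $\Pi$ is a linear forest $\varphi$ with $V(\varphi)\subseteq N(\Pi)$ and at least one edge. Its edges need not belong to $G$. A piece has $O(1)$ frames. A {\em completion} of $\varphi$ is a set of edges of $G$, each with one end in $\Pi$ and the other in $\Pi\cup V(\varphi)$, that together with $\varphi$ forms a single cycle through all of $V(\varphi)$.

Let $P$ be a cycle through $e_0$ that meets $\Pi$. Write $P_\Pi$ for the set of its edges with an end in $\Pi$, and $P[\Pi]$ for those with both ends in $\Pi$. The {\em frame of $P$} has vertex set $V(P)\cap N(\Pi)$. It has an edge for each subpath of $P$ between consecutive such vertices that avoids $\Pi$. One of these subpaths contains $e_0$. Replacing $P_\Pi$ by any completion of this frame gives a cycle through $e_0$. Each vertex of $N(\Pi)$ has as many edges into $\Pi$ in the new cycle as in $P$.

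Let $0<\epsilon<1$, and put
$$\kappa=\kappa_0+2k+1,\qquad h=\lceil36\kappa M\log(2n)/\epsilon\rceil,\qquad\lambda=36M/h.$$
Then $\lambda\log(2n)\le\epsilon$. The algorithm processes the pieces bottom-up. For each piece $\Pi$ and frame $\varphi$, it stores the heaviest completion $S(\Pi,\varphi)$ that it finds.

If $U=\emptyset$, then $|\Pi|\le k$ and we use brute force. Otherwise we compute the layering of Lemma~\ref{lem:layering}. We try all ways of marking at most $2k+1$ further nodes, and for each of them all pairs $(X,K')$ given by Lemma~\ref{lem:main}. For each pair we find a heaviest {\em assembled} completion of $\varphi$. This means a completion that is a union of
\begin{itemize}\setlength\itemsep{0mm}
\item edges of $G[\beta(t)]$ that are not in $E(K)\setminus E(K')$, and
\item at most one stored set $S(\Pi',\varphi')$ for each child $\Pi'$, where this set may touch a vertex of $U\setminus\Pi'$ only if that vertex has a neighbour in $\Pi'$ in the graph $K'$.
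\end{itemize}

\begin{lemma}\label{lem:dp}
A heaviest assembled completion, if one exists, can be found in time $2^{O(h)}n^{O(1)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:main}(ii) we can compute a tree decomposition of width $O(h)$ of $K'$ with its atoms contracted. Absorb the children, and add $A_t$ to every bag. Now each permitted edge lies in a bag. For each child, so do all vertices outside it that its permitted sets can touch. Make the decomposition binary, introduce each permitted edge and each child at one such bag, and process it bottom-up.

A partial solution at a node is a union of choices for the edges and children introduced in its subtree. Since $\varphi$ has an edge, we only keep linear forests, and all ends of their paths must lie in the bag. Group them by the degrees of the vertices in the bag, which gives $3^{O(h)}$ groups.

Fix a group and a choice for the remaining edges and children. Whether a member of the group extends by this choice to a completion depends only on the matching formed by the ends of its paths. When the degrees fit, the condition is that this matching forms a single cycle with the one given by the remaining choices and $\varphi$. So by Proposition~\ref{prop:rank} it is enough to keep $2^{O(h)}$ members of each group. Each table is computed from those of its children in time $2^{O(h)}n^{O(1)}$. At the root we test every remaining partial solution against $\varphi$.
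\end{proof}

The next lemma shows that the losses telescope.

\begin{lemma}\label{lem:invariant}
Let $P$ be a cycle through $e_0$ that meets a piece $\Pi$, and let $\varphi$ be its frame. Then $S(\Pi,\varphi)$ exists, and
$$w(S(\Pi,\varphi))\ge w(P_\Pi)-\lambda\log(2|\Pi|)\cdot w(P[\Pi]).$$
\end{lemma}

\begin{proof}
We use induction from the leaves. The case $U=\emptyset$ is clear, so let $W=|U|\geq1$. At most $2k$ edges of $P$ leave $U$, because $N(U)\subseteq A_t$. Consider the iteration that marks the nodes containing their ends in $U$, and also the node of the child with more than $W/2$ vertices, if there is one.

Fix a pair $(X,K')$ of this iteration, and let $T$ be the set of edges of $P$ with no end in $X$. As $X$ avoids the marked parts, $T$ contains every edge of $P$ outside $K$, including $e_0$. Apply Lemma~\ref{lem:main}(iii) to $G^*=K\cup P$. We get a $T$-cycle $P'$ that avoids $E(K)\setminus E(K')$ and has exactly the same edges outside $K$ as $P$. Thus $P'$ meets $\Pi$ and has frame $\varphi$.

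Go through the children $\Pi'$ met by $P'$ one at a time. Replace the edges incident with $\Pi'$ by $S(\Pi',\varphi')$, where $\varphi'$ is the frame of the current cycle at $\Pi'$. This set exists by induction. The replacement does not change the edges incident with other children. It touches only those vertices of $N(\Pi')$ that $P'$ joins to $\Pi'$. So the result is an assembled completion of $\varphi$.

Put $c_e=1-\lambda\log(2|\Pi'|)$ if both ends of $e$ lie in a child $\Pi'$, and $c_e=1$ otherwise. All $c_e$ are nonnegative. By induction, our completion has weight at least
$$\sum_{e\in P'_\Pi}c_e\,w(e)\ \ge\sum_{e\in P_\Pi\cap T}c_e\,w(e).$$

Now choose the pair uniformly at random, and let $p_e$ be the probability that $e\notin T$. The expected coefficient of $w(e)$ in the last sum is at least $c_e-p_e$. We bound it using Lemma~\ref{lem:main}(i).
\begin{itemize}\setlength\itemsep{0mm}
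\item If $e$ has an end outside $\Pi$, then $c_e=1$ and $p_e=0$.
\item If $e$ lies inside a child with more than $W/2$ vertices, then $p_e=0$ and $c_e\ge1-\lambda\log(2W)$.
\item If $e$ lies inside a child $\Pi'$ with $|\Pi'|\le W/2$, then
$$p_e\le\tfrac{\lambda}{2}\log(2W/|\Pi'|)\le\lambda\log(W/|\Pi'|),$$
so $c_e-p_e\ge1-\lambda\log(2W)$.
\item In the remaining case $c_e=1$. Each end of $e$ lies in $X$ with probability at most $\frac\lambda2\log(2W)$, so $p_e\le\lambda\log(2W)$.
\end{itemize}
Since $W\le|\Pi|$, some pair attains the stated bound.
\end{proof}

We arrive at the main result of the paper.

\begin{theorem}\label{thm:main}
Fix a graph $H$. There is a deterministic algorithm that, given an $H$-minor-free graph $G$ with nonnegative edge weights, an edge $e_0$ lying on a cycle, and $0<\epsilon<1$, finds in time $n^{O(1/\epsilon)}$ a cycle through $e_0$ of weight at least $1-\epsilon$ times the maximum.
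\end{theorem}

\begin{proof}
Let $P$ be an optimal cycle. The path $P-\{a,b\}$ lies in one component $\Pi$ of $G-\{a,b\}$. This is a piece at the root, and the frame $\varphi$ of $P$ is the single edge $ab$. By Lemma~\ref{lem:invariant}, $S(\Pi,\varphi)\cup\{e_0\}$ is a cycle of weight at least $(1-\lambda\log(2n))\,w(P)\ge(1-\epsilon)\,w(P)$. We return the heaviest cycle of this form over all pieces at the root.

There are polynomially many pieces. For each we try $n^{O(1)}$ markings, at most $h$ pairs per marking, and $O(1)$ frames. By Lemma~\ref{lem:dp} the total time is $2^{O(h)}n^{O(1)}=n^{O(1/\epsilon)}$.
\end{proof}

\section{Applications}

\subsection{Path and Cycle Problems}

We now allow nonnegative weights on both vertices and edges. For cycles, vertex weights are removed by adding $(w(u)+w(v))/2$ to the weight of every edge $uv$. Trying every edge as $e_0$ then gives a PTAS for {\sc Longest Cycle}. With weight one on a set of terminals and zero elsewhere, it finds a cycle through nearly as many terminals as possible.

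Adding $j$ vertices to an $H$-minor-free graph gives a graph with no clique minor on $|V(H)|+j$ vertices. So Theorem~\ref{thm:main} remains available after such a step. For {\sc Longest $(s,t)$-Path}, add a path $s,a,b,t$ whose new vertices and edges have weight zero, and take $e_0=ab$. For {\sc Longest Path} we treat a more general problem, where $p\ge1$ is fixed.

\begin{center}
\fbox{\begin{minipage}{13cm}
{\sc Longest $p$-Path Packing}\\
{\sl Input:} A graph $G$ with nonnegative vertex and edge weights.\\
{\sl Objective:} Find at most $p$ vertex-disjoint paths of maximum total weight.
\end{minipage}}
\end{center}

Add vertices $a_0,\dots,a_p$, each adjacent to all of $V(G)$, and the edge $e_0=a_0a_p$. All new vertices and edges have weight zero. Deleting the new vertices from a cycle through $e_0$ leaves at most $p$ paths of the same total weight. Conversely, any nonempty family of at most $p$ disjoint paths extends to such a cycle.

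\begin{corollary}\label{cor:paths}
For every fixed $H$ and $p$, the weighted versions of {\sc Longest Path}, {\sc Longest Cycle}, {\sc Longest $(s,t)$-Path} and {\sc Longest $p$-Path Packing} have deterministic $(1-\epsilon)$-approximation algorithms running in time $n^{O(1/\epsilon)}$ on $H$-minor-free graphs. In particular, in a Hamiltonian $H$-minor-free graph one can find a cycle on at least $(1-\epsilon)n$ vertices in this time.
\end{corollary}

\subsection{A Dichotomy}

Bazgan, Santha and Tuza~\cite{BST99} proved that {\sc Longest Path} has no polynomial time constant factor approximation on cubic graphs unless $\mathrm{P}=\mathrm{NP}$. A cubic graph that is a minor of $G$ is also a topological minor of $G$. So a class that is closed under topological minors and excludes no minor contains all cubic graphs. With Corollary~\ref{cor:paths} this gives the following.

\begin{corollary}
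Let $\mathcal G$ be a graph class closed under topological minors. If $\mathcal G$ excludes some graph as a minor, then {\sc Longest Path} has a PTAS on $\mathcal G$. Otherwise it has no polynomial time constant factor approximation on $\mathcal G$ unless $\mathrm{P}=\mathrm{NP}$.
\end{corollary}

The dependence of the exponent on $\epsilon$ comes only from the width $h=O(\epsilon^{-1}\log n)$. The logarithm enters twice: as the depth needed to reduce the number of arcs to two, and as the sum of the losses along nested pieces. We do not know whether {\sc Longest Path} has an EPTAS on $H$-minor-free graphs. A version of our construction with width $O(\log n)+f(\epsilon)\cdot o(\log n)$ would give one.

\end{document}
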